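\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{dem}[1][]{\par\noindent{\bf Proof #1: }}{\hfill$\Box$\par\medskip}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lim}{\operatorname{Lim}}
\title{Locally interacting SDEs driven by stable processes\\
and nonlinear fractional diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ particles in $\R^d$, each driven by a symmetric stable process
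multiplied by a function of the surrounding density. This density is measured at
the scale $n^{-1/d}$ of the distance between neighbours, so that no law of large
numbers operates in the coefficient. The system is in general not reversible, and
its stationary states are unknown. Under a monotonicity hypothesis on the
coefficient, we prove that the empirical measure converges to the solution of
$\partial_tu=-(-\Delta)^{\alpha/2}\Phi(u)$ for an effective nonlinearity $\Phi$,
and that the trajectories converge to independent solutions of the associated
nonlinear SDE. The interaction need not be weak. In dimensions one and two, the
result covers bounded regularizations of the porous medium coefficient for all
exponents $1<m\le 1+2/d$, once the mean number of neighbours exceeds a constant.
The main tool is an estimate, uniform in $n$, on the influence of one additional
particle.
\end{abstract}

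\noindent The subject of this paper is the system of stochastic differential
equations
\begin{equation}\label{model}
\begin{cases}
X^{i}_t=X^{i}_0+\int_0^t\phi\big(g_\eps*\nu^n_{s^-}(X^{i}_{s^-})\big)^{1/\alpha}dZ^i_s,
\quad 1\le i\le n,\\
\nu^n_s=\frac1n\sum_{j=1}^n\delta_{X^j_s}.
\end{cases}
\end{equation}
The $Z^i$ are independent isotropic $\alpha$-stable processes in $\R^d$, with
$0<\alpha<2$ and generator $D^\alpha=-(-\Delta)^{\alpha/2}$. The function $\phi$ is
positive, and $g_\eps=\eps^{-d}g(\cdot/\eps)$ for a probability density $g$.
Jourdain, M\'el\'eard and Woyczynski \cite{JMW} proposed the case $d=1$, $g$
Gaussian, $\phi(u)=u^{m-1}$ as a microscopic counterpart of the fractional porous
medium equation $\partial_tp=D^\alpha(p^m)$. They keep $\eps$ fixed, and therefore
reach only a mollified equation.

To obtain a local nonlinearity, one lets $\eps\to0$ as $n\to\infty$. This is
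usually done in the moderate regime $n\eps^d\to\infty$ of Oelschl\"ager \cite{Oe},
where each particle has a diverging number of neighbours. Density-dependent
Brownian coefficients are treated in \cite{JM} for a slowly vanishing $\eps$, and in
\cite{Wo} by successive limits. Kim and Park \cite{KP} have recently covered the
whole moderate regime for an interaction through the drift.

We address the {\it local regime} $n\eps^d\to\lambda\in(0,\infty)$. The coefficient
of each particle then remains random, neighbours remain correlated, and the problem
is that of a hydrodynamic limit. Such limits are known for reversible interacting
diffusions (Varadhan \cite{Va}, Butt\`a and Lebowitz \cite{BL}), and for lattice
gases with long jumps (Jara \cite{Ja}, Cardoso, de Paula and Gon\c calves
\cite{CPG}). These results rest on explicit invariant measures, as do the entropy
methods of \cite{GPV,Yau}; see the discussion in \cite{DF}. For \eqref{model} no
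such measure is available. Reversibility would require a density whose product with
the speed of particle $i$ is independent of the position of that particle, for every
$i$. This can be achieved for an exponential $\phi$, but not in general. Nor is
there an order-preserving coupling to fall back on. We know of no earlier result on
\eqref{model} in the local regime.

The first section states the main result, Theorem \ref{main}, for a general
coefficient. It provides an increasing function $\Phi$ such that the empirical
measure converges to the solution of $\partial_tu=D^\alpha\Phi(u)$. It also gives
trajectorial propagation of chaos towards the nonlinear process
$dX_t=(\Phi(u_t)/u_t)^{1/\alpha}(X_{t^-})\,dZ_t$.

In the second section, we estimate the change produced in an expectation by adding
one particle. We commute this operation with the generator, in the spirit of Bakry
and \'Emery \cite{BE} and of the discrete Bochner formulas of \cite{BCDP}, but
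without a reference measure. The obstacle is that the new particle modifies the
intensity of infinitely many small jumps of its neighbours, which is a singular
perturbation. We overcome it by using the symmetry of second differences and working
in a space of analytic functions.

The third section constructs $\Phi$ and proves a local equilibrium estimate that is
valid for every configuration. The fourth section completes the proof. The idea of
deducing hydrodynamics from continuous dependence on the initial configuration goes
back to Fritz \cite{Fr}, and the use of a negative Sobolev norm follows
\cite{CY,FS}. These three works concern reversible Ginzburg--Landau models.

In the last section we return to \eqref{model} with
\begin{equation}\label{phim}
\phi(u)=\Big(\frac{\delta+u}{1+\delta u}\Big)^{m-1},\qquad 0<\delta<1,
\end{equation}
a bounded regularization of $u^{m-1}$ in which $\delta$ may be arbitrarily small.
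For $d\le2$, $1<m\le1+2/d$, a suitable kernel and every sufficiently large fixed
$\lambda$, the theorem applies, and the effective speed differs from $\phi$ by
$O(\lambda^{-1/2})$. In any dimension it applies when $|m-1|$ is below a threshold
which does not depend on $\delta$.

{\bf Notations :} The positive constants $c,C$ never depend on the number or the
positions of the particles. We write $(\cdot,\cdot)$ for the $L^2$ product and for
the pairing of measures with functions, $\|\cdot\|_p$ for the $L^p$ norm, and
$\hat f(\xi)=\int e^{-\ii\xi\cdot x}f(x)dx$. We set $|x|_1=\sum_k|x_k|$,
$B_R=\{|x|\le R\}$ and $\square_l=l+[0,1)^d$ for $l\in\Z^d$. The L\'evy measure of
$Z^i$ is $\beta(dz)=K|z|^{-d-\alpha}dz$. A {\it configuration} is a finite sum
$\eta=\sum_i\delta_{x_i}$, and $\eta^{i,z}=\eta-\delta_{x_i}+\delta_{x_i+z}$.
Finally, $N_\ell$ is the Gaussian density with
$\hat N_\ell(\xi)=e^{-\ell^2|\xi|^2}$.

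\section{The particle system and its limit}

\subsection{Assumptions on the coefficient}
Let
$$
G(x)=\prod_{k=1}^d\frac1{\pi\cosh x_k},\qquad
w(\xi)=\frac1{\hat G(\xi)}=\prod_{k=1}^d\cosh\frac{\pi\xi_k}2 ,
$$
and let $H$ be the Hilbert space of real functions such that
$\|f\|^2=(2\pi)^{-d}\int w|\hat f|^2<\infty$. It is the Hardy space of the tube
$\cT=\{z\in{\mathbb C}^d:\max_k|\operatorname{Im}z_k|<\pi/4\}$ (see
\cite[Chapter III]{SW}). If $\fm$ is the average of the Lebesgue measures on the
$2^d$ planes $\R^d+\ii y$, $y\in\{\pm\pi/4\}^d$, then Plancherel's formula gives
\begin{equation}\label{hardy}
\langle f,h\rangle=\re\int f\bar h\,d\fm,\qquad \langle G*v,f\rangle=(v,f).
\end{equation}
We call {\it multiplier} a function which is real on $\R^d$, holomorphic in $\cT$,
and bounded and continuous on $\overline\cT$. Multipliers act on $H$. By Sobolev's
embedding,
\begin{equation}\label{sob}
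\sum_{l\in\Z^d}\|f\|^2_{C^2(l+[-1,2]^d)}\le C\|f\|^2.
\end{equation}
For a configuration we set $\|\eta\|_*^2=(\eta,G*\eta)$. This quantity is comparable
to $\sum_l\eta(\square_l)^2$, which is at least the number of particles.

Let $a(x,\eta)$ be the speed of a particle at $x$ when the {\it other} particles
form the configuration $\eta$. For $\eta=\sum_i\delta_{x_i}$, define
$$
a_i=a(x_i,\eta-\delta_{x_i}),\qquad
b_i(x)=a(x_i,\eta-\delta_{x_i}+\delta_x)-a_i,\qquad
A_\eta h=a(\cdot,\eta)h+\sum_ih(x_i)b_i .
$$
Thus $A_\eta h(x)$ is the change in $\sum_ia_ih(x_i)$ when a particle is added at
$x$. We also use the weights $\omega(z)=\prod_k(1+z_k^2)^{-d}$ and
$\omega_i=\omega(\cdot-x_i)$.

\medskip\noindent{\bf Hypotheses (H):}

{\bf 1.} The function $a$ is translation invariant, and $0<a_-\le a\le a_+$.

{\bf 2.} The functions $a(\cdot,\eta)$ and $b_i$ are multipliers and, for some
$\theta>0$ and all $z\in\cT$,
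$$
|a(z,\eta)|\le C,\qquad |b_i(z)|\le \frac C{n_i}\,e^{-\theta|\re z-x_i|_1},
\qquad\mbox{where } n_i=\sum_je^{-\theta|x_j-x_i|_1}.
$$

{\bf 3.} There is $c_0>0$ such that, for every $\eta$ and every $h\in H$,
$$
\langle h,A_\eta h\rangle-\kappa_*\sum_i\frac1{a_i}\Big\|\frac{b_i}{\omega_i}h\Big\|^2
\ge c_0\|h\|^2,
$$
where $\kappa_*=\kappa_*(d,\alpha)$ is the constant of Lemma \ref{second} below.

\medskip
Hypothesis 3 says that the flux $\sum_ia_i\delta_{x_i}$ is a monotone function of
the configuration, with a margin that accounts for the discreteness of the
particles. It does not restrict the ratio $a_+/a_-$.

We have $\sum_{x_i\in\square_l}1/n_i\le C$. With \eqref{sob}, this gives
$\sum_ih(x_i)^2/n_i\le C\|h\|^2$. Since $\sum_i|b_i|\le C$ and
$\int|b_i|d\fm\le C/n_i$, the Cauchy--Schwarz inequality yields the first of the
bounds
\begin{equation}\label{bounds}
\|A_\eta h\|\le C\|h\|,\qquad \sum_i|b_i/\omega_i|^2\le C\mbox{ on }\overline\cT,\qquad
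\sup_i\sum_j|\nabla_{x_j}a_i|+\sup_j\sum_i|\nabla_{x_j}a_i|\le C .
\end{equation}
The second is immediate, and the third follows from Cauchy's estimates. These
estimates also bound the derivatives of $a_i$ of all orders in each $x_j$
separately. By elliptic regularity, $a_i\in C_b^\infty((\R^d)^n)$.

\subsection{The limit theorem}
Let $\eps=\eps_n$ satisfy $n\eps^d\to\lambda\in(0,\infty)$, and consider the system
\begin{equation}\label{sys}
X^i_t=X^i_0+\int_0^ta\Big(X^i_{s^-}/\eps,\ \sum_{j\ne i}\delta_{X^j_{s^-}/\eps}\Big)^{1/\alpha}dZ^i_s,
\qquad \mu_t=\eps^d\sum_{i=1}^n\delta_{X^i_t}.
\end{equation}
Its coefficients are Lipschitz continuous, so it has a unique strong solution and
its martingale problem is well posed \cite{Pr,Ku}. The {\it microscopic process}
$x^i_t=X^i_{\eps^\alpha t}/\eps$, $\eta_t=\sum_i\delta_{x^i_t}$, has generator
$\sum_ia_iD^\alpha_{x_i}$. We shall twice approximate this generator, for fixed $n$,
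by modifying the small jumps. The approximating processes then converge in law, by
\cite[Theorem IX.4.8]{JS}.

The initial positions are exchangeable and independent of the $Z^i$. We assume that,
for some bounded function $u_0$,
\begin{equation}\label{init}
\mu_0\to u_0(x)dx\ \mbox{ narrowly in probability},\qquad
\sup_n\E(\mu_0,G_\eps*\mu_0)<\infty .
\end{equation}
This holds for independent positions with a bounded density $u_0/\lambda$.

Let $\Phi$ be Lipschitz continuous and nondecreasing, with $\Phi(0)=0$. By
\cite[Section 2]{DEJ}, the equation
\begin{equation}\label{pde}
\partial_tu=D^\alpha\Phi(u),\qquad u|_{t=0}=u_0,
\end{equation}
has a unique distributional solution in
$(L^1\cap L^\infty)((0,T)\times\R^d)\cap C([0,T];L^1_{loc})$ for each $T$. This
solution conserves mass and satisfies $0\le u\le\|u_0\|_\infty$. It follows that
$\hat u_t=\hat u_0-|\xi|^\alpha\int_0^t\widehat{\Phi(u_s)}\,ds$.

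\begin{thm}\label{main}
Assume {\bf (H)}. There is a function $\Phi:\R_+\to\R_+$, depending only on $a$ and
$\alpha$, with $\Phi(0)=0$ and $c\le\Phi'\le C$ almost everywhere, which has the
following properties. Let $n\eps^d\to\lambda$, assume \eqref{init}, and let $u$
solve \eqref{pde}.

(i) For every $t\geq0$, $\mu_t$ converges narrowly to $u_t(x)dx$ in probability.

(ii) The nonlinear equation
\begin{equation}\label{nl}
X_t=X_0+\int_0^t\Big(\frac{\Phi(u_s)}{u_s}\Big)^{1/\alpha}(X_{s^-})\,dZ_s,
\qquad X_t\mbox{ has density }u_t/\lambda\mbox{ for all }t,
\end{equation}
has a weak solution, whose law $P$ is unique. For every $k$, the law of
$(X^1,\dots,X^k)$ converges to $P^{\otimes k}$ for the Skorokhod topology.
\end{thm}

The value of $\Phi(u)/u$ where $u=0$ plays no role. The next three sections are
devoted to the proof of Theorem \ref{main}.

\section{Influence of an additional particle}
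We work in microscopic variables. To deal with bounded operators, we fix
$r\in(0,1]$, cap the L\'evy measure at scale $r$, and kill the particles at a small
rate:
$$
\beta_r(dz)=K\max(|z|,r)^{-d-\alpha}dz,\qquad\gamma=r^{2-\alpha},
$$
$$
LF(\eta)=\sum_ia_i\int\big[F(\eta^{i,z})-F(\eta)\big]\beta_r(dz)
+\gamma\sum_i\big[F(\eta-\delta_{x_i})-F(\eta)\big].
$$
The killing will serve only to remove the regularization in Lemma \ref{remove}. Let
$P^r_t=e^{tL}$, and set
$$
\Lambda f(x)=\int\big(f(x)-f(x+z)\big)\beta_r(dz),\qquad\cE(f)=\langle f,\Lambda f\rangle .
$$
By scaling, the symbol $\chi_r(\xi)$ of $\Lambda$ is comparable to
$\min(|\xi|,1/r)^\alpha$. Unless stated otherwise, constants do not depend on $r$.
Our gradient is
$$\nabla^+F(x,\eta)=F(\eta+\delta_x)-F(\eta).$$

\begin{lem}\label{comm}
Let $\psi=\nabla^+F$, $\zeta_{i,z}=\psi(\cdot,\eta^{i,z})-\psi(\cdot,\eta)$ and
$U_i=\int(\zeta_{i,z}-\zeta_{i,z}(x_i))\beta_r(dz)$. Then
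$\nabla^+(L+\gamma)F=L\psi-\cR\psi$, where $L$ acts on $\eta$, $\Lambda$ acts on
$x$, and
\begin{align}
\cR\psi(x,\eta)&=a(x,\eta)\Lambda\psi(x,\eta)
+\sum_ib_i(x)\,\Lambda\psi(x_i,\eta-\delta_{x_i}+\delta_x)\label{R1}\\
&=(A_\eta\Lambda\psi)(x)-\sum_ib_i(x)U_i(x).\label{R2}
\end{align}
Moreover, the function $(x,z)\mapsto\zeta_{i,z}(x_i+x)-\zeta_{i,z}(x_i)$ is
symmetric.
\end{lem}

\begin{dem}
The jumps of the added particle contribute $-a\Lambda\psi$. Its killing contributes
$-\gamma\psi$, which cancels $\gamma\nabla^+F$. The other particles contribute
$L\psi+\sum_ib_i(x)Y_i(x)$, where
$$
Y_i(x)=\int\big[F(\eta^{i,z}+\delta_x)-F(\eta+\delta_x)\big]\beta_r(dz)
=-\Lambda\psi(x_i,\eta-\delta_{x_i}+\delta_x).
$$
This gives \eqref{R1}. The second expression shows that
$Y_i(x_i)=-\Lambda\psi(x_i,\eta)$, and the first that $Y_i(x)-Y_i(x_i)=U_i(x)$. This
gives \eqref{R2}. Finally, with
$f(x,z)=F(\eta-\delta_{x_i}+\delta_{x_i+x}+\delta_{x_i+z})$, the last function in the
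statement equals $f(x,z)-f(0,z)-f(x,0)+f(0,0)$.
\end{dem}

The term $U_i$ is an integral against $\beta_r$, whose mass blows up as $r\to0$. The
next lemma bounds it uniformly in $r$. The symmetry turns regularity in the position
of the added particle into regularity in the position of its neighbour.

\begin{lem}\label{second}
There is a constant $\kappa_*=\kappa_*(d,\alpha)$ with the following property. Let
$y\mapsto\zeta_y$ be a bounded measurable map from $\R^d$ to $H$ such that
$S(x,y)=\zeta_y(x)-\zeta_y(0)$ is symmetric. Then $U=\int S(\cdot,y)\beta_r(dy)$
satisfies
$$
\|\omega U\|^2\le\kappa_*\Gamma,\qquad\mbox{where }\Gamma=\int\cE(\zeta_y)\beta_r(dy).
$$
\end{lem}

\begin{dem}
Let $V(\xi,y)=\int e^{-\ii\xi\cdot x}\omega(x)S(x,y)dx$, so that
$\widehat{\omega U}(\xi)=\int V(\xi,y)\beta_r(dy)$. We extend $\cE$ to complex
functions by its Fourier expression, and let it ignore additive constants.

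{\it Step 1: two bounds on $V$.} We claim that
\begin{equation}\label{V}
\iint(1+\chi_r(\xi))w(\xi)|V(\xi,y)|^2d\xi\,\beta_r(dy)\le C\Gamma,\qquad
\int\cE(V(\xi,\cdot))\,d\xi\le C\Gamma .
\end{equation}
The weight $W=((1+\chi_r)w)^{1/2}$ satisfies
$W(\xi+\xi')\le CW(\xi)(1+|\xi'|)e^{\pi|\xi'|_1/4}$. The function $\hat\omega$ is
Lipschitz continuous, with $|\hat\omega|+|\nabla\hat\omega|\le Ce^{-0.9|\xi|_1}$, and
$0.9>\pi/4$. Write
$$
V(\xi,y)=(2\pi)^{-d}\int\hat\zeta_y(\xi')\big[\hat\omega(\xi-\xi')-\hat\omega(\xi)\big]d\xi'.
$$
The contribution of $|\xi'|\le1$ to $\|WV(\cdot,y)\|_2$ is at most
$C\int_{B_1}|\xi'||\hat\zeta_y|$. By Young's inequality, that of $|\xi'|>1$ is at
most $C\|W\hat\zeta_y\|_{L^2(B_1^c)}+C\int_{B_1^c}|\hat\zeta_y|$. All these terms are
bounded by $C\cE(\zeta_y)^{1/2}$, since $\chi_r\ge c\min(|\xi|,1)^\alpha$. This
proves the first bound.

By symmetry, $V(\xi,\cdot)=\int e^{-\ii\xi\cdot x}\omega(x)(\zeta_x-\zeta_x(0))dx$.
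Plancherel's formula shows that the second integral in \eqref{V} equals
$(2\pi)^d\int\omega(x)^2\cE(\zeta_x)dx$. This is at most $C\Gamma$ because
$\omega(x)^2dx\le C\beta_r(dx)$.

{\it Step 2: an interpolation inequality.} Let $f$ be the sum of a constant and an
element of the complexification of $H$, with $f(0)=0$. We claim that, for $R\ge1$,
\begin{equation}\label{interp}
\Big|\int f\,d\beta_r\Big|^2\le C\min(R,1/r)^\alpha\int|f|^2d\beta_r+Ce^{-R}\cE(f).
\end{equation}
If $R\ge1/r$, this is the Cauchy--Schwarz inequality. Otherwise let $s=1/R>r$. The
Cauchy--Schwarz inequality handles the integral over $|y|>s$. By the symmetry of
$\beta_r$, the integral over $B_s$ is at most $Cs^{2-\alpha}\sup_{B_s}|\nabla^2f|$.

Let $k_R=R^dk(R\,\cdot)$, where $\hat k\in C_c^\infty$ equals $1$ on $B_1$. For
$y_0\in B_s$ we have $|\nabla^2k_R(y_0-y)|\,dy\le CR^{2-\alpha}\beta_s(dy)$. Since
$\beta_s\le\beta_r$ and $\beta_s(\R^d)=CR^\alpha$, we get
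$$
\sup_{B_s}|\nabla^2(k_R*f)|\le CR^{2-\alpha/2}\Big(\int|f|^2d\beta_r\Big)^{1/2}.
$$
On the other hand,
$$
\|\nabla^2(f-k_R*f)\|_\infty^2\le C\cE(f)\int_{|\xi|>R}\frac{|\xi|^4}{w(\xi)}d\xi
\le Ce^{-R}\cE(f).
$$
This proves \eqref{interp}.

{\it Step 3.} Apply \eqref{interp} to $f=V(\xi,\cdot)$ with $R=1+\pi|\xi|_1/2$. Then
$w(\xi)e^{-R}\le1$ and $\min(R,1/r)^\alpha\le C(1+\chi_r(\xi))$. Multiply by
$w(\xi)$, integrate in $\xi$, and use \eqref{V}.
\end{dem}

For $\varphi\in H$, we set
$$
f_\varphi(\eta)=\sum_ia_i\varphi(x_i),\qquad
F^\varphi_t=\int_0^te^{\gamma s}P^r_sf_\varphi\,ds,\qquad
\psi^\varphi_t=\nabla^+F^\varphi_t .
$$
Recall that $\nabla^+f_\varphi=A_\eta\varphi$. The following estimates are the core
of the paper.

\begin{prop}\label{grad}
For every $\tau>0$, every $\varphi\in H$ and every configuration:

(a) $\displaystyle\|\psi^\varphi_\tau\|^2+\tau\cE(\psi^\varphi_\tau)
+\gamma\int_0^\tau P^r_{\tau-s}\Big[\sum_i
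\|\psi^\varphi_s(\cdot,\eta-\delta_{x_i})-\psi^\varphi_s(\cdot,\eta)\|^2\Big]ds
\le C\tau^2\|\varphi\|^2$.

(b) $\langle\varphi,\psi^\varphi_\tau\rangle\ge
c_0\tau\big(\|\varphi\|-C\tau\|\Lambda\varphi\|\big)_+^2$.

(c) $|\psi^G_\tau(x,\eta)|\le\tau k_\tau(x)$, where $k_\tau\in L^1(\R^d)$ depends on
$r$ and $\tau$ but not on $\eta$.
\end{prop}

\begin{dem}
For fixed $n$ and $r$, the operators $L$ and \eqref{R2} are bounded on the space of
bounded measurable $H$-valued functions of configurations with at most $n$ points.
Let $\partial_tF=(L+\gamma)F+f$, with $\nabla^+F_0$ and $\nabla^+f$ in this space.
Applying Lemma \ref{comm} to the exponential series, we see that $\psi_t=\nabla^+F_t$
belongs to this space and solves
\begin{equation}\label{psi}
\partial_t\psi=L\psi-\cR\psi+\nabla^+f .
\end{equation}
Put $h=\Lambda\psi$ and $\Gamma_i=\int\cE(\zeta_{i,z})\beta_r(dz)$. Since $\cE$ is a
nonnegative quadratic form,
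$L\cE(\psi)\ge2\langle h,L\psi\rangle+\sum_ia_i\Gamma_i$. Lemmas \ref{comm} and
\ref{second} give $\|\omega_iU_i\|^2\le\kappa_*\Gamma_i$. Hence, by \eqref{hardy},
$$
2|\langle h,b_iU_i\rangle|\le2\Big\|\frac{b_i}{\omega_i}h\Big\|\,\|\omega_iU_i\|
\le\frac{2\kappa_*}{a_i}\Big\|\frac{b_i}{\omega_i}h\Big\|^2+\frac{a_i}2\Gamma_i .
$$
Hypothesis 3 now yields
\begin{equation}\label{bochner}
(\partial_t-L)\cE(\psi)+2c_0\|h\|^2+\frac12\sum_ia_i\Gamma_i\le2\langle h,\nabla^+f\rangle .
\end{equation}
Also, by \eqref{bounds} and the pointwise Cauchy--Schwarz inequality,
$\|\cR\psi\|^2\le C(\|h\|^2+\sum_i\Gamma_i)$.

(a) Take $F=F^\varphi$, so that $\psi_0=0$ and $\|\nabla^+f\|\le C\|\varphi\|$.
Integrating \eqref{bochner} against $P^r_{\tau-s}$, we obtain
$$
\cE(\psi_\tau)+\int_0^\tau P^r_{\tau-s}\|\cR\psi_s\|^2ds\le C\tau\|\varphi\|^2 .
$$
By \eqref{psi}, along the process with generator $L$,
$$
\psi_{\tau-s}(\cdot,\eta_s)+\int_0^s(\nabla^+f-\cR\psi_{\tau-s'})(\cdot,\eta_{s'})\,ds',
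\qquad 0\le s\le\tau,
$$
is an $H$-valued martingale. Its terminal value has second moment at most
$C\tau^2\|\varphi\|^2$. This moment equals $\|\psi_\tau\|^2$ plus the expected sum of
the squared jumps, and the jumps due to killing give the third term in (a).

(b) The range of $\Lambda$ is dense in $H$, and both sides of (b) are continuous in
$\varphi$. We may therefore assume $\varphi=\Lambda\varphi_0$. The function
$F_0(\eta)=(\eta,\varphi_0)$ satisfies $(L+\gamma)F_0=-f_\varphi$, so that
$\nabla^+e^{t(L+\gamma)}F_0=\varphi_0-\psi^\varphi_t$. By \eqref{bochner} with $f=0$,
$$
2c_0\int_0^\tau P^r_{\tau-s}\|\varphi-\Lambda\psi^\varphi_s\|^2ds
\le\cE(\varphi_0)-\cE(\varphi_0-\psi^\varphi_\tau)\le2\langle\varphi,\psi^\varphi_\tau\rangle .
$$
It remains to note that, by (a),
$\langle\varphi,\varphi-\Lambda\psi^\varphi_s\rangle
\ge\|\varphi\|^2-C\tau\|\Lambda\varphi\|\,\|\varphi\|$.

(c) Let $M_t(l)$ be the supremum of $|\psi^G_t(x,\eta)|$ over $x\in\square_l$ and
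configurations with at most $n$ points. We use \eqref{psi} with the expression
\eqref{R1}. Hypothesis 2 and the finiteness of $\beta_r$ provide sequences
$M^0,k\in\ell^1(\Z^d)$, independent of $n$, such that
$M_t\le\int_0^t(M^0+k*M_s)ds$. Since $M$ is bounded, iteration gives
$M_\tau\le\sum_{j\ge0}\frac{\tau^{j+1}}{(j+1)!}k^{*j}*M^0$, which is summable.
\end{dem}

\section{Construction of the effective nonlinearity}
Let $\tau\ge1$. The time-averaged flux of the microscopic process started from
$\eta$, and its regularized version, are
$$
J_\tau(y,\eta)=\frac1\tau\int_0^\tau\E_\eta\Big[\sum_ia_i(\eta_s)G(y-x^i_s)\Big]ds,
\qquad J^r_\tau(y,\eta)=\frac1\tau F_\tau^{G(\cdot-y)}(\eta).
$$
For $v\in L^2$ we have $(J^r_\tau,v)=F^{G*v}_\tau/\tau$ and $\|G*v\|\le\|v\|_2$.
Bounds on $F^\varphi_\tau$ that are proportional to $\|\varphi\|$ thus become $L^2$
bounds on $J^r_\tau$.

\begin{lem}\label{remove}
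One has $\|J_\tau(\cdot,\eta)-J^r_\tau(\cdot,\eta)\|_2\le C_\tau r^{1-\alpha/2}\|\eta\|_*$.
\end{lem}

\begin{dem}
Uniformly in $r$, $|\Lambda G(x)|\le C(1+|x|)^{-d-\alpha}$, and killing decreases
$\|\eta\|_*$. Hence $L\|\eta\|_*^2\le C\|\eta\|_*^2$ and
$P^r_s\|\eta\|_*^2\le e^{Cs}\|\eta\|_*^2$. By \eqref{sob}, it follows that
$|F^\varphi_s|\le C_\tau\|\varphi\|\,\|\eta\|_*$ for $s\le\tau$.

For a bounded number of particles, $L$ is a continuously differentiable function of
$r$ in operator norm, and
$$
\partial_rF^\varphi_\tau=\int_0^\tau e^{\gamma(\tau-s)}P^r_{\tau-s}
(\partial_rL+\partial_r\gamma)F^\varphi_s\,ds .
$$
The measure $\partial_r\beta_r$ is symmetric, carried by $B_r$, and has total
variation $Cr^{-1-\alpha}$. Moreover $\partial_r\gamma=(2-\alpha)r^{1-\alpha}$.
Taylor's formula and \eqref{sob} give
\begin{align*}
|\partial_rL\,F^\varphi_s(\eta)|
&\le Cr^{1-\alpha}\sum_i\|\psi^\varphi_s(\cdot,\eta-\delta_{x_i})\|_{C^2(x_i+B_1)}\\
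&\le Cr^{1-\alpha}\|\eta\|_*\Big(\|\psi^\varphi_s(\cdot,\eta)\|^2
+\sum_i\|\psi^\varphi_s(\cdot,\eta-\delta_{x_i})-\psi^\varphi_s(\cdot,\eta)\|^2\Big)^{1/2}.
\end{align*}
By Proposition \ref{grad}(a) and the Cauchy--Schwarz inequality,
$$
|\partial_rF^\varphi_\tau|\le C_\tau r^{1-\alpha}\gamma^{-1/2}\|\varphi\|\,\|\eta\|_*
=C_\tau r^{-\alpha/2}\|\varphi\|\,\|\eta\|_* .
$$
We integrate this bound from $0$ to $r$. As $r\to0$, the regularized process
converges in law to the microscopic process, and $f_\varphi$ is bounded and
continuous on $(\R^d)^n$. The lemma follows by duality.
\end{dem}

From now on, we choose $r=r(\tau)$ such that $C_\tau r^{1-\alpha/2}\le1/\tau$.

For a nonnegative $\rho\in L^1$, let $\pi_\rho$ denote the expectation under the
Poisson law with intensity $\rho$. If $F$ grows at most linearly in the number of
particles, differentiating the series which defines $\pi_\rho F$ gives
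\begin{equation}\label{poisson}
\pi_{\rho'}F-\pi_\rho F=\int_0^1\pi_{\rho+s(\rho'-\rho)}(\rho'-\rho,\nabla^+F)\,ds .
\end{equation}
For a finite signed measure $v$, set
$$
[v]_\tau^2=\int\frac{\hat G(\xi)|\hat v(\xi)|^2}{1+\tau\min(|\xi|,1)^\alpha}\,d\xi .
$$
Proposition \ref{grad}(a) implies that
$|(v,\psi^\varphi_\tau)|\le C\tau\|\varphi\|[v]_\tau$. We use this to compare an
arbitrary configuration with a Poisson one. The argument is reminiscent of Marton's
transportation inequalities \cite{Ma}.

\begin{lem}\label{transport}
If $\eta$ has $n$ points, then
$\|J^r_\tau(\cdot,\eta)-\pi_\rho J^r_\tau\|_2\le C([\eta-\rho]_\tau+\sqrt n\,[\delta_0]_\tau)$.
\end{lem}

\begin{dem}
For $s\in[0,1]$, let $\sigma_i$ be independent Bernoulli variables with mean $s$. Let
$\eta(s)$ be the sum of $\sum_i(1-\sigma_i)\delta_{x_i}$ and an independent Poisson
configuration with intensity $s\rho$. For $F=F^\varphi_\tau$ and
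$\psi=\psi^\varphi_\tau$,
\begin{align*}
\frac d{ds}\E F(\eta(s))&=\E\big(\rho,\psi(\cdot,\eta(s))\big)
-\sum_i\E\big[\psi(x_i,\eta(s))\,\big|\,\sigma_i=1\big]\\
&=\E\Big(\rho-\eta-\frac1s\sum_i(\sigma_i-s)\delta_{x_i},\ \psi(\cdot,\eta(s))\Big).
\end{align*}
By independence, $\E[\sum_i(\sigma_i-s)\delta_{x_i}]_\tau^2\le ns[\delta_0]_\tau^2$.
The derivative is thus bounded by
$C\tau\|\varphi\|([\eta-\rho]_\tau+\sqrt{n/s}\,[\delta_0]_\tau)$, which is integrable
in $s$.
\end{dem}

By Proposition \ref{grad}(c), translation invariance and \eqref{poisson}, the limit
$$
\Phi_\tau(\bar\rho)=\lim_{R\to\infty}\pi_{\bar\rho{\bf 1}_{B_R}}J^r_\tau(0,\cdot)
$$
exists for every constant $\bar\rho\ge0$, and
\begin{equation}\label{local}
|\pi_\rho J^r_\tau(y,\cdot)-\Phi_\tau(\bar\rho)|\le\int k_\tau(x)|\rho(y+x)-\bar\rho|\,dx .
\end{equation}
In words, $\Phi_\tau(\bar\rho)$ is the total speed per unit volume, averaged over
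$[0,\tau]$, of a system started from a Poisson law with density $\bar\rho$.

\begin{prop}\label{block}
One has $\Phi_\tau(0)=0$ and $c_0\le\Phi_\tau'\le C$ almost everywhere, uniformly in
$\tau$. Moreover, for $\ell\ge1$ and every configuration,
$$
\|J_\tau(\cdot,\eta)-\Phi_\tau(N_\ell*\eta)\|_2
\le C[\eta-N_\ell*\eta]_\tau+\big({\sf e}(\tau)+{\sf e}_\tau(\ell)\big)\|\eta\|_*,
$$
where ${\sf e}(\tau)\to0$ as $\tau\to\infty$, and ${\sf e}_\tau(\ell)\to0$ as
$\ell\to\infty$ for each $\tau$.
\end{prop}

\begin{dem}
Let $\bar\rho<\bar\rho'$ and $h=G*{\bf 1}_{B_R}$. Apply \eqref{poisson} to
$F^h_\tau/\tau=\int_{B_R}J^r_\tau(y,\cdot)dy$, between the intensities
$\bar\rho{\bf 1}_{B_R}$ and $\bar\rho'{\bf 1}_{B_R}$. By \eqref{local}, the left-hand
side is $|B_R|(\Phi_\tau(\bar\rho')-\Phi_\tau(\bar\rho)+o(1))$ as $R\to\infty$. By
\eqref{hardy}, the right-hand side is $\bar\rho'-\bar\rho$ times an average of
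$\langle h,\psi^h_\tau\rangle/\tau$. We have $\|h\|^2\sim|B_R|$, and
$\|\Lambda h\|^2=o(|B_R|)$ because $\chi_r$ is bounded, continuous and vanishes at
$0$. The bounds on $\Phi_\tau'$ follow from Proposition \ref{grad}(a) and (b).

Now let $\rho=N_\ell*\eta$. Plancherel's formula gives
$\|\rho(\cdot+x)-\rho\|_2\le C\min(1,|x|/\ell)\|\eta\|_*$. Using \eqref{local} with
$\bar\rho=\rho(y)$, we get
$$
\|\pi_\rho J^r_\tau-\Phi_\tau(\rho)\|_2\le{\sf e}_\tau(\ell)\|\eta\|_*,\qquad
{\sf e}_\tau(\ell)=C\int k_\tau(x)\min(1,|x|/\ell)dx .
$$
Lemmas \ref{remove} and \ref{transport} conclude the proof, with
${\sf e}(\tau)=1/\tau+C[\delta_0]_\tau$.
\end{dem}

By Ascoli's theorem, $\Phi_\tau$ converges locally uniformly along some sequence
$\tau\to\infty$. We fix such a sequence and call the limit $\Phi$.

\section{Propagation of chaos}

\subsection{Convergence of the time marginals}
We return to \eqref{sys} and prove Theorem \ref{main}(i). Let $a_i(t)$ be the speed
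of particle $i$ at time $t$, and let $({\mathcal F}_t)$ be the filtration of the
system. Set
$$
q_t=\eps^d\sum_ia_i(t)\delta_{X^i_t},\qquad Q_t=G_\eps*q_t,\qquad
\bar Q_t=\frac1\tau\int_0^\tau\E[Q_{t+\eps^\alpha s}|{\mathcal F}_t]\,ds,\qquad
\rho_t=N_{\ell\eps}*\mu_t .
$$
At the point $\eps y$, the last two functions equal $J_\tau(y,\eta)$ and
$N_\ell*\eta(y)$, where $\eta=\eta_{t/\eps^\alpha}$. By It\^o's formula,
$\hat\mu_t+|\xi|^\alpha\int_0^t\hat q_sds$ is a martingale with bracket
$2\eps^d|\xi|^\alpha\int_0^tq_s(\R^d)ds$. Therefore, for $v=0$ and for $v=u$,
\begin{equation}\label{ito}
\E|\hat\mu_t-\hat v_t|^2+2|\xi|^\alpha\int_0^t\E\re\Big[\overline{(\hat\mu_s-\hat v_s)}
\big(\hat q_s-\widehat{\Phi(v_s)}\big)\Big]ds
\le\E|\hat\mu_0-\hat v_0|^2+2a_+n\eps^{2d}|\xi|^\alpha t .
\end{equation}
Note that $\hat\mu$, $\hat q$, $\hat u$ and $\widehat{\Phi(u)}$ are uniformly
bounded.

\medskip\noindent{\it An a priori bound.} Take $v=0$, multiply \eqref{ito} by
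$\hat G(\eps\xi)|\xi|^{-\alpha}$, and integrate over $|\xi|\ge1$. By \eqref{init}, we
get $\int_0^T\E(\mu_t,G_\eps*q_t)dt\le C_T$ for every $T$. Since $G>0$ and
$a_-\mu\le q\le a_+\mu$, we deduce that
\begin{equation}\label{apriori}
\int_0^T\E\int\hat G(\eps\xi)\big(|\hat\mu_t|^2+|\hat q_t|^2\big)d\xi\,dt\le C_T .
\end{equation}
We fix $T$ and write $\|\cdot\|_{(T)}$ for the norm of
$L^2(\Omega\times[0,T]\times\R^d)$. By \eqref{apriori}, $Q$, $\bar Q$ and $\rho$ are
bounded in this norm, uniformly in $\tau$ and $\ell\geq1$ for large $n$.

\medskip\noindent{\it Local equilibrium.} Let ${\mathfrak s}_n$ be the image under
$\xi\mapsto\eps\xi$ of the measure $\hat G(\eps\xi)\int_0^T\E|\hat\mu_t|^2dt\,d\xi$.
These measures have bounded mass. It is enough to prove the theorem along a
subsequence for which they converge weakly, on the one-point compactification of
$\R^d$, to a finite measure ${\mathfrak s}$. We write
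$$\Lim=\limsup_{\tau\to\infty}\ \limsup_{\ell\to\infty}\ \limsup_{n\to\infty},$$
the limits being taken along the chosen sequences. After rescaling, Proposition
\ref{block} gives
\begin{equation}\label{le}
\Lim\|\bar Q-\Phi_\tau(\rho)\|_{(T)}^2\le C\limsup_{\tau\to\infty}\ \sup_\ell
\int\frac{(1-e^{-\ell^2|\xi|^2})^2}{1+\tau\min(|\xi|,1)^\alpha}\,{\mathfrak s}(d\xi)=0 .
\end{equation}
Indeed, the integrand vanishes at $\xi=0$, and elsewhere it is bounded by a function
which does not depend on $\ell$ and decreases to $0$ as $\tau\to\infty$.

\medskip\noindent{\it Averaging in time.} For $h\le\tau\eps^\alpha$,
$$
\E|\hat\mu_{s+h}-\hat\mu_s|^2\le2h|\xi|^{2\alpha}\int_s^{s+h}\E|\hat q_{s'}|^2ds'
+Ch\eps^d|\xi|^\alpha .
$$
Multiplying by $e^{-2\ell^2\eps^2|\xi|^2}$ and using \eqref{apriori}, we obtain
$\|\rho_{\cdot+h}-\rho\|_{(T)}^2\le C(\tau^2\ell^{-2\alpha}+\tau\ell^{-d-\alpha})$.
Also, $\|u_{\cdot+h}-u\|_{(T)}\to0$ as $h\to0$. Let $t\le T$, and let
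$\vartheta\in C_c^1((0,t))$ take values in $[0,1]$. The process $\vartheta(\rho-u)$ is
adapted. Transferring the time shift in $\bar Q$ to this process, we find
\begin{equation}\label{avg}
\Lim\Big|\int_0^t\vartheta(s)\,\E(\rho_s-u_s,Q_s-\bar Q_s)\,ds\Big|=0 .
\end{equation}

\medskip\noindent{\it The energy estimate.} Let $\kappa>0$ and
$\Theta(\xi)=\hat G(\eps\xi)e^{-\ell^2\eps^2|\xi|^2}|\xi|^{-\alpha}{\bf 1}_{\{|\xi|\ge\kappa\}}$.
By \eqref{init}, $\E\int\Theta|\hat\mu_0-\hat u_0|^2\to0$. Indeed, dominated
convergence applies on $B_R$, and the complement contributes $O(R^{-\alpha})$. We
multiply \eqref{ito} for $v=u$ by $\Theta$ and integrate. Since
$N_{\ell\eps}*u\to u$ and $G_\eps*\Phi(u)\to\Phi(u)$ in $L^2$, we obtain, as
$n\to\infty$,
$$
(2\pi)^{-d}\,\E\int\Theta|\hat\mu_t-\hat u_t|^2+2\int_0^t\E(\rho_s-u_s,Q_s-\Phi(u_s))\,ds
\le C\kappa^d+C\ell^{-d}+o(1).
$$
The integrand of the second term is at least $-(u,Q)-(\rho,\Phi(u))\ge-C$. We may
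therefore insert $\vartheta$ at the cost $C\int_0^t(1-\vartheta)$. By \eqref{avg} and
\eqref{le}, we may then replace $Q$ by $\Phi_\tau(\rho)$. We may also replace
$\Phi(u)$ by $\Phi_\tau(u)$, by dominated convergence. As $\Phi_\tau'\ge c_0$, this
leaves
$$
\Lim\Big(\E\int\Theta|\hat\mu_t-\hat u_t|^2+\int_0^t\vartheta\,\E\|\rho_s-u_s\|_2^2ds\Big)
\le C\kappa^d+C\int_0^t(1-\vartheta).
$$
Let $\vartheta$ increase to $1$ and $\kappa$ decrease to $0$. Then
$\E\int_{B_R}|\hat\mu_t-\hat u_t|^2\to0$ for every $R$. The total masses converge, so
assertion (i) follows. With \eqref{le}, we also get, for every compact
$I\subset(0,T)$,
\begin{equation}\label{strong}
\Lim\int_I\E\big(\|\rho_s-u_s\|_2^2+\|\bar Q_s-\Phi(u_s)\|_2^2\big)ds=0 .
\end{equation}

\begin{rem}\rm
The whole family $\Phi_\tau$ converges. Indeed, by (i), two limit points $\Phi$ and
$\tilde\Phi$ produce the same solution $u$. Hence $\Phi(u_t)=\tilde\Phi(u_t)$ for
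almost every $t$. Letting $t\to0$, with $u_0$ a multiple of an indicator function,
gives $\Phi=\tilde\Phi$.
\end{rem}

\subsection{Convergence of the trajectories}
It remains to exclude that some particles stay faster than their neighbours over
macroscopic times. Let $P_t$ be the semigroup of the labelled microscopic process
${\bf x}=(x_1,\dots,x_n)$. For a function $F$ of ${\bf x}$, set
$$
\cD_jF({\bf x})=\int|F({\bf x}^{j,z})-F({\bf x})|^2\beta(dz),\qquad\cD=\sum_j\cD_j,
$$
where ${\bf x}^{j,z}$ is obtained by adding $z$ to $x_j$. The next lemma is proved by
Bernstein's method.

\begin{lem}\label{bern}
For $f\in C_b^\infty((\R^d)^n)$, the Lipschitz constant of $P_tf$ for the Euclidean
norm is at most $C(\sup|f|+\sup|\nabla f|)$, uniformly in $n$ and $t$.
\end{lem}

\begin{dem}
Let $L'$ be the generator in which the jumps smaller than $r$ occur at the constant
speed $a_+$, the other jumps being unchanged. It is the sum of the generator of a
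L\'evy process and an operator which is bounded on every $C_b^k$. Hence
$F=e^{tL'}f\in C_b^\infty$. Put
$I_jF=\int_{|z|>r}(F({\bf x}^{j,z})-F({\bf x}))\beta(dz)$. Then
$\nabla_jL'F=L'\nabla_jF+\sum_i\nabla_ja_i\,I_iF$. By \eqref{bounds} and Schur's test,
$$
(\partial_t-L')|\nabla F|^2\le\sum_j\Big(-a_-\cD_j(\nabla_jF)+C|\nabla_jF|^2+C|I_jF|^2\Big).
$$
Also $(\partial_t-L')F^2\le-a_-\cD F$.

Consider $F$ as a function of the displacement $z$ of $x_j$ alone. Let $s>r$, and let
$k_s$ be a smooth mollifier carried by $B_s$. Then
\begin{align*}
\nabla F(0)&=\int(\nabla F(0)-\nabla F)\,k_s-\int(F-F(0))\,\nabla k_s,\\
\int_{r<|z|<s}(F-F(0))\,d\beta&=\int_0^1\!\int_{r<|z|<s}(\nabla F(s'z)-\nabla F(0))\cdot z\,\beta(dz)\,ds'.
\end{align*}
The image of $\beta$ under $z\mapsto s'z$ is $s'^\alpha\beta$. The Cauchy--Schwarz
inequality therefore gives
$$
|\nabla_jF|^2+|I_jF|^2\le C(s^\alpha+s^{2-\alpha})\cD_j(\nabla_jF)+C_s\cD_jF .
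$$
Choosing $s$ small and then $C'$ large, independently of $r$, we get
$(\partial_t-L')(|\nabla F|^2+C'F^2)\le0$. We conclude by the maximum principle and by
letting $r\to0$.
\end{dem}

\begin{lem}\label{clock}
Let $t<T$, $f\in C_b^\infty(\R^d)$ and $\tilde a\in C_b^\infty(\R_+\times\R^d)$. Set
$V_i=\int_0^t(a_i(s)-\tilde a_s(X^i_s))f(X^i_s)ds$. Then
$$
\limsup_{n\to\infty}\frac1n\sum_i\E V_i^2\le C\int_0^t\|\Phi(u_s)-\tilde a_su_s\|_1ds,
$$
where $C$ depends on $\tilde a$ only through $\|\tilde a\|_\infty$.
\end{lem}

\begin{dem}
Let $v^i(s,{\bf x})$ be the expectation of the part over $[s,t]$ of the integral
defining $V_i$, given that the microscopic positions at macroscopic time $s$ are
${\bf x}$. This function is bounded. By Lemma \ref{bern} and \eqref{bounds}, it is
Lipschitz continuous in ${\bf x}$, uniformly in $n$. By symmetry, $v^i=v^j$ when
$x_i=x_j$. Let $y^i_s$ be the value of $v^i$ along the process, multiplied by
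$f(X^i_s)$, and write $\tilde a_i=\tilde a_s(X^i_s)$. Then
$$
\E V_i^2=2\int_0^t\E\big[y^i_s(a_i(s)-\tilde a_i)\big]ds .
$$
The martingale $\E[V_i|{\mathcal F}_s]$ is bounded. Its quadratic variation gives,
uniformly in $i$ and $n$,
\begin{equation}\label{qv}
\int_0^t\E\,\cD v^i\,ds\le C\eps^\alpha,\qquad
\lim_{h\to0}\int_0^{t-h}\E|y^i_{s+h}-y^i_s|\,ds=0 .
\end{equation}
By the second relation, we may replace $a_i(s)$ by
$\bar a_i=\frac1\tau\int_0^\tau\E[a_i(s+\eps^\alpha s')|{\mathcal F}_s]ds'$, with an
error which vanishes as $n\to\infty$.

Put $k_i=N_\ell(\cdot-x_i)$, $\varrho=\sum_ik_i$ and $p_{ij}=\int k_ik_j/\varrho$. The
matrix $(p_{ij})$ is symmetric and stochastic, and
$\sum_{i,j}p_{ij}|x_i-x_j|\le Cn\ell$. We insert $\int k_i=1$ and compare $y^i$ with
the local average $\sum_jy^jk_j/\varrho$. This gives
\begin{equation}\label{split}
\Big|\sum_iy^i(\bar a_i-\tilde a_i)\Big|\le C\sum_{i,j}p_{ij}|y^i-y^j|
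+C\Big\|\sum_ik_i(\bar a_i-\tilde a_i)\Big\|_1 .
\end{equation}

Suppose that $|x_i-x_j|\le R$, and let $\kappa\le1$. After a jump which brings $x_j$
within distance $\kappa$ of $x_i$, we have $|v^i-v^j|\le C\kappa$. Averaging over
these jumps, we obtain, before the jump,
$$
|v^i-v^j|\le C\kappa+C_{R,\kappa}\big((\cD v^i)^{1/2}+(\cD v^j)^{1/2}\big).
$$
By \eqref{qv}, the first term on the right of \eqref{split}, divided by $n$ and
integrated over $\Omega\times[0,t]$, is at most $C(\kappa+\ell/R)+o(1)$. It therefore
vanishes as $n\to\infty$.

We turn to the second term. Since $a\le a_+$, the displacements of the particles
during the microscopic time $\tau$ are tight, uniformly in the initial
configuration. Hence $\frac1n\|\sum_ik_i\bar a_i-N_\ell*J_\tau\|_1\to0$ as
$\ell\to\infty$, uniformly in $n$ and ${\bf x}$. Also,
$\|\sum_ik_i\tilde a_i-\tilde a_s(\eps\,\cdot)\varrho\|_1=O(n\eps\ell)$. After
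rescaling, we are left with
$C\int_0^t\E\|N_{\ell\eps}*\bar Q_s-\tilde a_s\rho_s\|_1ds$. The integrand is bounded,
and the contribution of $|x|>R$ is uniformly small for large $R$, by the tightness of
the positions. The conclusion follows from \eqref{strong}.
\end{dem}

\begin{dem}[of Theorem \ref{main}(ii)]
Let $A=\Phi(u)/u$, which we take between $c_0$ and $C$ everywhere. The weak solutions
of \eqref{nl} correspond to the solutions of the martingale problem for
$A_tD^\alpha$ with marginals $u_t/\lambda$; see \cite{Ku}.

We first prove uniqueness, by the usual reduction to the linearized equation
(compare \cite{BR}). Suppose that two solutions give the same law to
$(X_{t_1},\dots,X_{t_k})$, where $0=t_1<\dots<t_k$. Weight both by the same bounded
function of these variables. For $t\ge t_k$, the difference of the weighted laws of
$X_t$ has a density $v_t$, with $|v_t|\le Cu_t$ and
$\hat v_t=-|\xi|^\alpha\int_{t_k}^t\widehat{A_sv_s}\,ds$. Thus
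$$
\int_{|\xi|>\kappa}\frac{|\hat v_t|^2}{|\xi|^{\alpha}}
=-2\int_{t_k}^t\int_{|\xi|>\kappa}\re\big(\overline{\hat v_s}\,\widehat{A_sv_s}\big)
\ \underset{\kappa\to0}{\longrightarrow}\ -2(2\pi)^d\int_{t_k}^t\!\int A_sv_s^2\le0 .
$$
Hence $v_t=0$. By induction, all finite-dimensional distributions coincide.

Since $a\le a_+$, Aldous' criterion shows that the laws of $X^1$ are tight and that
their limits have no fixed time of discontinuity. By \cite[Proposition 2.2]{Sz}, the
random measures $\Pi^n=\frac1n\sum_i\delta_{X^i}$ are tight. Let $\Pi$ be a limit
point. By (i), its marginals are almost surely $u_t/\lambda$. Take
$f\in C_b^\infty$, $s<t$, and a bounded continuous function $\Xi$ of finitely many
coordinates before time $s$. For a law $P$ on the path space, set
$$
M_{\tilde a}(P)=\E_P\Big[\Xi\Big(f(X_t)-f(X_s)-\int_s^t(\tilde a_{s'}D^\alpha f)(X_{s'})ds'\Big)\Big].
$$
The martingales associated with distinct particles are orthogonal. For smooth
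$\tilde a$, Lemma \ref{clock} applied to $D^\alpha f$ therefore gives
$$
\E|M_{\tilde a}(\Pi)|=\lim_n\E|M_{\tilde a}(\Pi^n)|
\le C\Big(\int_0^t\!\int|A-\tilde a|\,u\Big)^{1/2}.
$$
Let $\tilde a$ tend boundedly to $A$ in $L^1(u\,dx\,dt)$. Since the marginals of $\Pi$
are known, we get $M_A(\Pi)=0$ almost surely. Using a countable family of tests, we
conclude that $\Pi$ almost surely solves the martingale problem. This proves
existence, and $\Pi=P$ by uniqueness. Propagation of chaos follows from
\cite[Proposition 2.2]{Sz}.
\end{dem}

\section{The case of a coefficient of porous medium type}
When $n\eps^d=\lambda$, the system \eqref{model} is \eqref{sys} with
\begin{equation}\label{coef}
a(x,\eta)=\phi\big(\lambda^{-1}(g(0)+g*\eta(x))\big).
\end{equation}
If {\bf (H)} holds, then $\nu^n_t$ converges to the solution of
$\partial_tp=D^\alpha\Psi_\lambda(p)$, where $\Psi_\lambda(p)=\Phi(\lambda p)/\lambda$
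and $\Phi$ is associated with \eqref{coef}.

\begin{thm}\label{pm}
(i) Let $d\in\{1,2\}$ and $g=G$. Let $\phi$ be holomorphic in a neighbourhood of the
closed sector $\Sigma=\{|\arg u|\le d\pi/4\}\cup\{0\}$ and bounded on $\Sigma$. Assume
that $\inf_\Sigma\re\phi>0$ and that $\phi$ is real and nondecreasing on $\R_+$. Then
there is $\lambda_0$ such that, for $\lambda\ge\lambda_0$, Hypotheses {\bf (H)} hold
and
\begin{equation}\label{close}
\sup_{p>0}\Big|\frac{\Psi_\lambda(p)}p-\phi(p)\Big|\le\frac C{\sqrt\lambda},
\end{equation}
with $C$ independent of $\lambda$. This applies to \eqref{phim} for every
$\delta\in(0,1)$ and every $1<m\le1+2/d$.

(ii) Let $d\ge1$ and $g(x)=d^{-d}G(x/d)$. There is $m_0=m_0(d,\alpha)>0$ such that
{\bf (H)} holds for \eqref{phim} whenever $|m-1|\le m_0$, $\delta\in(0,1)$ and
$\lambda\ge1/\delta$.
\end{thm}

\begin{dem}
We use the inequality $|\arg\cosh(x+\ii y)|\le|y|$, valid for $|y|<\pi/2$.

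{\it Verification of {\bf (H)} in case (i).} On $\overline\cT$, the function $G$ takes
its values in the convex cone $\Sigma$, and $|G(z)|\le Ce^{-|\re z|_1}$. Thus
$a(\cdot,\eta)$ is a multiplier and $\re a\ge\inf_\Sigma\re\phi$. Take $\theta=1$ and
put $s_i=G*\eta(x_i)/\lambda\ge cn_i/\lambda$. Then
$b_i=\phi(s_i+G(\cdot-x_i)/\lambda)-\phi(s_i)$. For large $\lambda$, Cauchy's estimates
on $\phi'$ and $\phi''$ give
$$
|b_i(z)|\le C\frac{e^{-|\re z-x_i|_1}}{\lambda+n_i},\qquad
\Big|b_i(z)-\frac{\phi'(s_i)}\lambda G(z-x_i)\Big|\le C\frac{e^{-|\re z-x_i|_1}}{\lambda n_i}.
$$
Hypotheses 1 and 2 follow. Since $\langle h,G(\cdot-x_i)\rangle=h(x_i)$, the argument
which led to \eqref{bounds} gives
$$
\langle h,A_\eta h\rangle\ge\int\re a\,|h|^2d\fm+\sum_i\frac{\phi'(s_i)}\lambda h(x_i)^2
-\frac C\lambda\|h\|^2,\qquad\sum_i\Big|\frac{b_i}{\omega_i}\Big|^2\le\frac C\lambda .
$$
The terms $\phi'(s_i)h(x_i)^2$ are nonnegative, so Hypothesis 3 holds for large
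$\lambda$. As for \eqref{phim}, the map $u\mapsto(\delta+u)/(1+\delta u)$ sends
$\Sigma\cup\{\infty\}$ to a compact subset of the interior of $\Sigma$. Its power
$m-1$ therefore has a real part bounded away from zero when
$0<(m-1)d\pi/4\le\pi/2$.

{\it Proof of \eqref{close}.} Start from independent positions, with
$u_0=\lambda p{\bf 1}_E$ for a ball $E$ of volume $1/p$. Put
$\phi_\lambda=\phi(\cdot/\lambda)$, $\bar\mu=G_\eps*\mu$ and $\bar u=G_\eps*u$, so that
$q=\phi_\lambda(\bar\mu)\mu$. Multiply \eqref{ito} for $v=u$ by
$\hat G(\eps\xi)|\xi|^{-\alpha}{\bf 1}_{\{|\xi|\ge\kappa\}}$, integrate, and let
$n\to\infty$ and then $\kappa\to0$. We get
$$
\limsup_n\int_0^t\E(\bar\mu-\bar u,q-\Phi(u))\,ds\le G(0)a_+\lambda t .
$$
The pairing on the left equals
$$
\big(\mu,(\bar\mu-\bar u)(\phi_\lambda(\bar\mu)-\phi_\lambda(\bar u))\big)
+\big(\mu-u,\phi_\lambda(\bar u)(\bar\mu-\bar u)\big)
+\big(\bar\mu-\bar u,u\phi_\lambda(\bar u)-\Phi(u)\big).
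$$
By \eqref{apriori} and Theorem \ref{main}, $\E\bar\mu-\bar u$ tends weakly to $0$ in
$L^2([0,t]\times\R^d)$. The third term thus disappears in the limit. In microscopic
variables, the second term is $\eps^d\langle h,\phi_\lambda(\bar u)h\rangle$ with
$h=\bar\mu-\bar u$. It is nonnegative by \eqref{hardy}, because $\bar u$ maps
$\overline\cT$ into $\Sigma$. The first term is at least
$c\lambda(\mu,|\phi_\lambda(\bar\mu)-\phi_\lambda(\bar u)|^2)$, since $\phi_\lambda$ is
nondecreasing with Lipschitz constant $C/\lambda$. By the Cauchy--Schwarz inequality,
the total variation of $\E q-\phi_\lambda(\bar u)\E\mu$ on $[0,t]\times\R^d$ is
asymptotically at most $Ct\sqrt\lambda$.

Now $\E q\to\Phi(u)$ as distributions, by the equations for $\E\hat\mu$ and $\hat u$.
Also $\phi_\lambda(\bar u)\E\mu\to\phi_\lambda(u)u$. To see this, replace $u$ by a
continuous nonnegative $u'$ with compact support, at the cost
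$C\int_0^t(\E\bar\mu,|u-u'|)ds$, which \eqref{apriori} makes arbitrarily small. Hence
$\int_0^t\|\Phi(u_s)-u_s\phi_\lambda(u_s)\|_1ds\le Ct\sqrt\lambda$. Dividing by $t$ and
letting $t\to0$ gives \eqref{close}.

{\it Case (ii).} We may assume $|m-1|\le1$. The constants below depend only on $d$. On
$\overline\cT$ we have $|\arg g|\le\pi/4$, and $|g(z)|$ is comparable to
$e^{-|\re z|_1/d}$. Take $\theta=1/d$ and put $t_i(z)=|\re z-x_i|_1/d$. The function
${\mathfrak a}(s)=\phi(s/\lambda-\delta)$ is holomorphic for $\re s>0$ and satisfies
$|s{\mathfrak a}'/{\mathfrak a}|\le|m-1|$ there. We have $a(z,\eta)={\mathfrak a}(s(z))$
and $a_i={\mathfrak a}(s_i)$, where
$$
s(z)=\lambda\delta+g(0)+g*\eta(z),\qquad s_i=\lambda\delta+g*\eta(x_i)\ge\max(1,cn_i).
$$
Moreover, $|\arg s(z)|\le\pi/4$ and $ce^{-t_i}\le|s(z)|/s_i\le Ce^{t_i}$. It follows
that
$$
\re a\ge\frac{|a|}2,\qquad a_i\le Ce^{t_i}|a(z,\eta)|,\qquad
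|b_i|\le C|m-1|\frac{a_i}{n_i}e^{-t_i}.
$$
Since $\delta\le|a|\le1/\delta$, Hypotheses 1 and 2 hold. By \eqref{hardy},
$|h(x_i)|\le C\int e^{-t_i}|h|d\fm$. Therefore
$$
\Big|\sum_ih(x_i)\langle h,b_i\rangle\Big|
\le C|m-1|\sum_i\frac1{n_i}\Big(\int e^{-t_i/2}|a|^{1/2}|h|\,d\fm\Big)^2
\le C|m-1|\int|a||h|^2d\fm .
$$
Similarly, $\sum_ia_i^{-1}|b_i/\omega_i|^2\le C|m-1|^2|a|$ on $\overline\cT$. When
$|m-1|$ is small, the left-hand side of Hypothesis 3 is thus at least
$\frac14\int|a||h|^2d\fm\ge\frac\delta4\|h\|^2$.
\end{dem}

\begin{rem}\rm
In \cite{JMW}, the existence of an approximating particle system is taken as the
criterion for a nonlinear fractional equation to be physically meaningful. Theorem
\ref{pm} meets this criterion for an equation with a pointwise nonlinearity, using
particles which have a finite mean number of neighbours. In case (i) with
\eqref{phim}, the function $\Psi_\lambda$ converges locally uniformly to $p^m$ as
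$\lambda\to\infty$ and then $\delta\to0$. By the stability results of
\cite[Section 2]{DEJ}, the corresponding solutions converge in
$C([0,T];L^1_{loc})$ to the solution of $\partial_tp=D^\alpha(p^m)$. For fixed
$\lambda$, the nonlinearity is defined through the long-time behaviour of the
microscopic system, and we have no closed formula for it.

Some cases remain out of reach. The coefficient must be bounded above and below, and
the Gaussian kernel of \cite{JMW} is not covered. Hypothesis 3 is imposed on every
configuration, including very unlikely ones, which is the source of the restrictions
on $m$. The proof gives no rate of convergence in $n$. Finally, Lemma \ref{second}
uses the jumps of the noise in an essential way, so the Brownian case is not treated.
\end{rem}

\end{document}
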